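\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\Ac}{\mathscr{A}}
\newcommand{\Os}{\mathscr{O}}
\newcommand{\Gs}{\mathscr{G}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}

\title[Generic blowup for a semilinear parabolic system]{Genericity and stability of the blowup profile for a non-variational semilinear parabolic system}
\author{Claude}
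\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35B44, 35K58; Secondary: 35B40, 35B53, 35K57.}
\keywords{Blowup profile, genericity, stability, semilinear parabolic system}

\begin{document}

\begin{abstract}
We study the system
$$\partial_t u=\Delta u+|v|^{p-1}v,\qquad \partial_t v=\mu\Delta v+|u|^{q-1}u$$
in $\RN$, for arbitrary $N\ge1$, $p,q>1$ and $\mu>0$. Ghoul, Nguyen and Zaag constructed a stable solution which blows up at one point with an explicit profile, and conjectured that this profile is generic. We prove the conjecture. For an open and dense set of data in $L^\infty\times L^\infty$, the solution blows up in finite time at exactly one point, with that profile up to sign. No assumption of sign, symmetry, subcriticality or blowup rate is made. We also improve the error in the profile from $s^{-1/2}$ to $s^{-1}\log s$, where $s=|\log(T-t)|$. The proof contains the scalar equation as a special case, and so extends the one-dimensional genericity theorem of Herrero and Vel\'azquez to all dimensions and all exponents.
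\end{abstract}

\maketitle

\section{Introduction.}

This paper deals with the typical blowup behavior of solutions of
\begin{equation}\label{PS}
\left\{\begin{array}{ll}
\partial_t u=\Delta u+|v|^{p-1}v,\quad&\partial_t v=\mu\Delta v+|u|^{q-1}u,\\
u(\cdot,0)=u_0,&v(\cdot,0)=v_0,
\end{array}\right.
\end{equation}
in $\RN$, where $p,q>1$ and $\mu>0$. Bounded data give a unique maximal solution, which is classical on an interval $(0,T)$. If $T<\infty$, its $L^\infty$ norm tends to infinity as $t\to T$. We call $a\in\RN$ a blowup point if the solution is unbounded in every neighborhood of $(a,T)$. The system has the spatially constant solution
$$\Big(\Gamma(T-t)^{-\frac{p+1}{pq-1}},\ \gamma(T-t)^{-\frac{q+1}{pq-1}}\Big),\qquad \gamma^p=\frac{p+1}{pq-1}\Gamma,\quad \Gamma^q=\frac{q+1}{pq-1}\gamma .$$
Blowup is of \emph{Type I} if $(|u|,|v|)$ is bounded by a multiple of this solution, and of \emph{Type II} otherwise.

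We first recall what is known for the scalar equation
\begin{equation}\label{scalar}
\partial_t u=\Delta u+|u|^{p-1}u .
\end{equation}
If $(N-2)p<N+2$, blowup is of Type I, and near each blowup point the solution behaves like the ODE solution \cite{GK,GMS}. The finer asymptotics were classified in \cite{FK,HV2,Vel}. The simplest one is a profile in the variable $x/\sqrt{(T-t)|\log(T-t)|}$. Solutions with this profile were constructed in \cite{BK,MZ97}. Its stability was proved in \cite{MZ97,FMZ} and, for all $p>1$, by Harada \cite{Har}; see also \cite{CMR}. For supercritical $p$ other behaviors occur, including non-constant self-similar blowup \cite{CRS} and Type II blowup at arbitrarily fast rates \cite{QS}.

Much less is known about genericity. Herrero and Vel\'azquez \cite{HV1} proved that the stable profile is generic among nonnegative blowup solutions when $N=1$. They announced the same for $N\ge2$, but to our knowledge no proof has appeared. For supercritical $p$ and radial nonnegative data, Matano and Merle \cite{MM} showed that blowup is of Type I along a ray of initial data, with finitely many exceptions.

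System \eqref{PS} has no gradient structure. For $\mu=1$, rates and profiles of positive solutions were studied in \cite{AHV,Z01} under restrictions on $p$ and $q$. For general $\mu$, single point blowup of radially decreasing Type I solutions was proved in \cite{MST}. The closest work to ours is that of Ghoul, Nguyen and Zaag \cite{GNZ}. Let
\begin{equation}\label{profile}
\begin{gathered}
\Phi^*(z)=\Gamma(1+b|z|^2)^{-\frac{p+1}{pq-1}},\qquad \Psi^*(z)=\gamma(1+b|z|^2)^{-\frac{q+1}{pq-1}},\\
b=\frac{(pq-1)(2pq+p+q)}{4pq(p+1)(q+1)(1+\mu)} .
\end{gathered}
\end{equation}
Their Theorem 1.1 provides a solution which blows up at one point with the profile $(\Phi^*,\Psi^*)$, up to an error $O(|\log(T-t)|^{-1/2})$. They also prove its stability, and conjecture in \cite[Remark 1.9]{GNZ} that the profile is generic. Our main result proves this conjecture.

\begin{theorem}[Genericity of the profile \eqref{profile}]\label{th1}
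Let $N\ge1$, $p,q>1$ and $\mu>0$. There is an open and dense set $\mathscr U\subset L^\infty(\RN)\times L^\infty(\RN)$ such that, for $(u_0,v_0)\in\mathscr U$, either $(u,v)$ or $(-u,-v)$ has the following properties.

\noindent $(i)$ Both components blow up at a finite time $T$ at one point $a$, and they are bounded outside every neighborhood of $a$.

\noindent $(ii)$ Put $s=|\log(T-t)|$ and $z=(x-a)/\sqrt{(T-t)s}$. For $t$ close to $T$,
\begin{equation}\label{main}
\big\|(T-t)^{\frac{p+1}{pq-1}}u(x,t)-\Phi^*(z)\big\|_{L^\infty(\RN)}+\big\|(T-t)^{\frac{q+1}{pq-1}}v(x,t)-\Psi^*(z)\big\|_{L^\infty(\RN)}\le\frac{C\log s}{s}.
\end{equation}

\noindent $(iii)$ As $t\to T$, $(u,v)\to(u^*,v^*)$ in $C^2_{loc}(\RN\setminus\{a\})$, and as $x\to a$,
$$u^*(x)\sim\Gamma\Big(\frac{b|x-a|^2}{2|\log|x-a||}\Big)^{-\frac{p+1}{pq-1}},\qquad v^*(x)\sim\gamma\Big(\frac{b|x-a|^2}{2|\log|x-a||}\Big)^{-\frac{q+1}{pq-1}} .$$
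\end{theorem}

\begin{remark}
By translation and scaling, $a$ and $T$ can be prescribed. Thus Theorem \ref{th1} contains \cite[Theorem 1.1]{GNZ}, with a smaller error. It also shows that every other behavior is confined to a nowhere dense set of data. This includes Type II blowup, non-constant self-similar blowup, and blowup at several points or at infinity. We do not classify these exceptional solutions.
\end{remark}

\begin{remark}
The proof shows that the error at $x=a$ is exactly of order $1/s$. So at most the factor $\log s$ could be removed from \eqref{main}. We do not decide whether it can.
\end{remark}

The generic set has an intrinsic description. Let $\Gs$ be the set of data for which $T<\infty$ and, for some $a$, the left-hand side of \eqref{main} tends to zero. We will take $\mathscr U=\Gs\cup(-\Gs)$.

\begin{theorem}[Stability of the profile \eqref{profile}]\label{th2}
The set $\Gs$ is open, and $T$ and $a$ are continuous on it. Every solution with data in $\Gs$ satisfies $(i)$--$(iii)$ of Theorem \ref{th1}.
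\end{theorem}

Stability is stated in \cite[Theorem 1.8]{GNZ} for solutions with error $O(s^{-1/2})$, and the argument given there starts from the constructed solution. Theorem \ref{th2} applies to any solution with the profile, with no assumption on the rate.

The first step of our proof gives a statement which holds on every line of a fixed direction.

\begin{theorem}[Almost every shift of the data gives Type I blowup]\label{th3}
Let $u_0,v_0\in L^\infty(\RN)$. For almost every $\lambda\in\R$, the solution with data $(u_0+\lambda,v_0+\lambda)$ blows up at a finite time $T$, and
$$(T-t)^{\frac{p+1}{pq-1}}\|u(t)\|_{L^\infty}\to\Gamma,\qquad (T-t)^{\frac{q+1}{pq-1}}\|v(t)\|_{L^\infty}\to\gamma\qquad\text{as }t\to T.$$
\end{theorem}

Finally, we treat data in the space $C_0(\RN)$ of continuous functions vanishing at infinity, and the scalar equation.

\begin{theorem}[Decaying data and the scalar equation]\label{th4}\hfill

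\noindent $(i)$ Any data in $C_0(\RN)\times C_0(\RN)$ with $T<\infty$ are a uniform limit of data in $\mathscr U\cap(C_0(\RN)\times C_0(\RN))$. If the former are nonnegative, the latter can be taken nonnegative.

\noindent $(ii)$ Theorems \ref{th1}, \ref{th2}, \ref{th3} and part $(i)$ hold for \eqref{scalar}, for all $N\ge1$ and $p>1$, with $\Gamma=(p-1)^{-1/(p-1)}$ and $b=\frac{p-1}{4p}$.
\end{theorem}

Let us describe the proof. It uses no energy, and has three main parts.

\noindent - \emph{The blowup rate.} The derivative of the solution with respect to $\lambda$ dominates the nonlinearity. This is a differential inequality in $\lambda$, and it gives the Type I bound at every $\lambda$ where the blowup time is differentiable. The inequality is a variant of that of Friedman and McLeod \cite{FM}. The use of almost everywhere differentiability is in the spirit of Struwe's monotonicity trick \cite{Str}. Ordered families of data play a related role in \cite{MM} and, for mean curvature flow, in \cite{CCMS}.

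\noindent - \emph{The ODE regime.} A Liouville theorem shows that the resulting blowup limits are convex in $x$, hence independent of $x$. The argument is modeled on White's proof of convexity for mean convex flows \cite{Wh}. As in \cite{FMZ}, a Liouville theorem then gives stability.

\noindent - \emph{Nondegeneracy.} We show that degenerate blowup points correspond to critical values in a finite-dimensional family of data, and remove them by a Sard-type lemma. The family is built from backward uniqueness, as in \cite{HV1}. For mean curvature flow, degenerate singularities are perturbed away in \cite{SX,DHS}.

Section \ref{s:formal} fixes the notation and gives a formal explanation. Section \ref{s:form} defines the ODE regime and studies the linearized operator. Section \ref{s:gen} proves the genericity results from five propositions. Four of these are proved in Section \ref{s:tech}. The last one is proved in Section \ref{s:stab}, together with Theorem \ref{th2}.

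\section{A formal analysis.}\label{s:formal}

From now on we write $w=(w_1,w_2)=(u,v)$, with initial data $g$ and maximal time $T=T(g)$. Indices are taken modulo $2$, inequalities between vectors are componentwise, and $\one=(1,1)$. We put
\begin{gather*}
(p_1,p_2)=(p,q),\quad(\mu_1,\mu_2)=(1,\mu),\quad(\gamma_1,\gamma_2)=(\Gamma,\gamma),\quad(\Phi_1^*,\Phi_2^*)=(\Phi^*,\Psi^*),\\
f_i(r)=|r|^{p_i-1}r,\quad\alpha_i=\frac{p_i+1}{pq-1},\quad\kappa_i=\alpha_i+1,\quad\varpi=\Big(\frac1{\kappa_1}+\frac1{\kappa_2}\Big)^{-1},\quad\pi_i=\frac{\varpi}{\kappa_i}.
\end{gather*}
The system becomes
\begin{equation}\label{sys}
\partial_tw_i=\mu_i\Delta w_i+f_i(w_{i+1}),
\end{equation}
and we have the identities
\begin{equation}\label{ident}
p_i\alpha_{i+1}=\kappa_i,\qquad\gamma_{i+1}^{p_i}=\alpha_i\gamma_i,\qquad \frac1b=4\varpi(\mu_1+\mu_2).
\end{equation}

The rest of this section is heuristic and is not used in the proofs. If $w_i=\gamma_ih_i^{-\alpha_i}$, then
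$$\partial_th_i=\mu_i\Big(\Delta h_i-\kappa_i\frac{|\nabla h_i|^2}{h_i}\Big)-\Big(\frac{h_i}{h_{i+1}}\Big)^{\kappa_i}.$$
Suppose that $h_1$ and $h_2$ are close to one function $h$. Averaging with the weights $\pi_i$ cancels the terms linear in $h_1-h_2$, and leaves
$$\partial_th\approx(\pi_1\mu_1+\pi_2\mu_2)\Delta h-\frac{|\nabla h|^2}{4bh}-1 .$$
Inserting $h\approx T-t+x\cdot Ax$ gives $dA/ds=-A^2/b$, where $s=-\log(T-t)$. If $A$ is positive definite, then $A\sim(b/s)\,\mathrm{Id}$, which is the profile \eqref{profile}. The profile should therefore appear whenever $h$ has a unique, nondegenerate minimum. This suggests a version of Sard's theorem, once we know that the solution enters the regime just described.

\section{Formulation of the problem.}\label{s:form}

\subsection{The ODE regime.}
The linearization of \eqref{sys} is
\begin{equation}\label{lin}
\partial_t\zeta_i=\mu_i\Delta\zeta_i+f_i'(w_{i+1})\zeta_{i+1}.
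\end{equation}
It is solved by $\partial_tw$ and by the directional derivatives $\partial_\omega w$, $\omega\in\RN$. We denote by $\zeta_\phi$ its solution with initial data $\phi$.

We use the following standard facts without comment. Both systems obey the comparison principle (Lemma \ref{A:comp}). The function $T$ is lower semicontinuous. For $0<t<T$ the map $g\mapsto w(t)$ is $C^1$ from $L^\infty$ to the bounded $C^1$ functions, with derivative $\phi\mapsto\zeta_\phi(t)$. A bound for $w$ in a parabolic cylinder gives H\"older bounds for $\partial_tw$ and $D^kw$, $k\le3$, in smaller cylinders with the same top. In particular, a locally bounded sequence of solutions has a subsequence which converges locally uniformly, together with these derivatives.

System \eqref{sys} is invariant under $w\mapsto-w$ and under the rescalings
$$w_i^{x_0,t_0,\tau}(x,t)=\tau^{\alpha_i}w_i(x_0+\sqrt\tau x,\ t_0+\tau t).$$
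Let $\Wb^\ell_i(t)=\gamma_i(\ell-t)^{-\alpha_i}$ and $\Wb^\infty=0$. These solutions take their values in the curve $\mathscr C=\{(\gamma_1r^{\alpha_1},\gamma_2r^{\alpha_2}):r\ge0\}$. We measure the size of a solution by
$$[w]=\max_i|w_i/\gamma_i|^{1/\alpha_i},\qquad\rho(t)=\Big(\sup_x[w(x,t)]\Big)^{-1},\qquad r(x,t)=\rho(t)[w(x,t)].$$
Comparison with $\pm\Wb^\ell$ gives
\begin{equation}\label{rho}
\rho(t)\le T-t,\qquad\rho(t)\le\rho(t')+t'-t\quad\text{for }t\le t'<T.
\end{equation}
When $w(t)\not\equiv0$, its distance to the ODE regime is measured by the scale invariant quantity
$$E(t)=\sup_x\operatorname{dist}\Big(\big(\rho(t)^{\alpha_i}w_i(x,t)\big)_{i=1,2},\ \mathscr C\Big)+\max_i\rho(t)^{\alpha_i+\frac12}\|\nabla w_i(t)\|_{L^\infty}.$$
It is continuous in $t>0$ and in $g$.

\begin{definition}[Blowup of ODE type]
We let $\Os$ be the set of $g$ such that $T<\infty$ and $E(t)\to0$ as $t\to T$. We let $\Os_c$ be the set of $g\in\Os$ such that $w$ is bounded on $\{|x|\ge R\}\times[0,T)$ for some $R$.
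\end{definition}

For $g\in\Os_c$, the blowup set is compact and nonempty, and $w$ is bounded outside each of its neighborhoods. The next remark follows at once from \eqref{rho} and the scale invariance of $\mathscr C$.

\begin{remark}\label{r:crit}
Suppose that $w$ blows up with Type I. Suppose also that, for any $x_n\in\RN$ and $\tau_n\to0$, every limit of $w^{x_n,T,\tau_n}$ on $\{t\le-1\}$ is of the form $\Wb^\ell$. Then $g\in\Os$.
\end{remark}

\subsection{Similarity variables.}
Given a blowup point $a$ and any $\R^2$-valued function $\zeta$, we set
$$\Phi_i(y,s)=e^{-\alpha_is}w_i(a+ye^{-s/2},T-e^{-s}),\qquad\hat\zeta_i(y,s)=\frac{e^{-\alpha_is}}{\alpha_i\gamma_i}\zeta_i(a+ye^{-s/2},T-e^{-s}).$$
The function $\xi_i=(\gamma_i-\Phi_i)/(\alpha_i\gamma_i)$ satisfies
\begin{equation}\label{xi}
\partial_s\xi=\Ac\xi-Q(\xi),
\end{equation}
where
\begin{gather*}
(\Ac\xi)_i=\mu_i\Delta\xi_i-\tfrac12y\cdot\nabla\xi_i+\xi_i+\kappa_i(\xi_{i+1}-\xi_i),\\
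Q_i(\xi)=f_i(1-\alpha_{i+1}\xi_{i+1})-1+\kappa_i\xi_{i+1}=\beta_i\xi_{i+1}^2+O(|\xi|^3),\qquad\beta_i=\tfrac12\kappa_i(\kappa_i-\alpha_{i+1}).
\end{gather*}
If $\zeta$ solves \eqref{lin}, then $\eta=\hat\zeta$ solves
\begin{equation}\label{eta}
\partial_s\eta_i=\mu_i\Delta\eta_i-\tfrac12y\cdot\nabla\eta_i-\alpha_i\eta_i+c_i(y,s)\eta_{i+1},
\end{equation}
with $c_i=\kappa_i|\Phi_{i+1}/\gamma_{i+1}|^{p_i-1}$. The difference of two solutions of \eqref{xi} also solves \eqref{eta}. In that case $c_i$ is the average of the same expression over the segment joining the two values of $\Phi$. For $c_i=\kappa_i$, \eqref{eta} reads $\partial_s\eta=\Ac\eta$. All solutions of \eqref{eta} that we consider are bounded on bounded intervals of time.

We call the coefficients \emph{$\delta$-admissible} at time $s$ if
$$0\le c_i\le\kappa_i+\delta\ \text{ on }\RN,\qquad|c_i-\kappa_i|\le\delta\ \text{ for }|y|\le1/\delta .$$
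Let $\jp y=(1+|y|^2)^{1/2}$. We work in the space $X$ of continuous functions $\RN\to\R^2$ with finite norm
$$\|\eta\|=\sup_{i,y}\ \jp y^{-4}|\eta_i(y)| .$$

\subsection{Spectral properties of $\Ac$.}
Let $(I_\sigma)$ be the Markov chain on $\{1,2\}$ which leaves the state $i$ at rate $\kappa_i$. Its invariant law is $(\pi_1,\pi_2)$. Let $\mathsf G$ be an independent standard Gaussian vector in $\RN$. The operator $\Ac-1$ generates an Ornstein--Uhlenbeck process with diffusivity $\mu_{I_\sigma}$. Conditioning on the chain gives the Mehler formula
\begin{equation}\label{mehler}
(e^{\sigma\Ac}\eta)_i(y)=e^\sigma\,\mathbb E_i\Big[\eta_{I_\sigma}\big(e^{-\sigma/2}y+\sqrt{2\Sigma_\sigma}\,\mathsf G\big)\Big],\qquad\Sigma_\sigma=\int_0^\sigma e^{r-\sigma}\mu_{I_r}\,dr .
\end{equation}
Using the stationary chain and $\Sigma=\int_{-\infty}^0e^r\mu_{I_r}dr$, we define
$$\nu(\eta)=\mathbb E\big[\eta_{I_0}(\sqrt{2\Sigma}\,\mathsf G)\big]=\sum_i\int\eta_i\,\nu_i\,dy .$$
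Since $\Sigma$ lies between $\mu_1$ and $\mu_2$, each $\nu_i$ is a radial Schwartz function, of mass $\pi_i$. Integrating by parts, we see that $\nu(D^k\eta)$ is defined and continuous on every polynomially weighted $L^\infty$ space. Stationarity and \eqref{mehler} give
\begin{equation}\label{comm}
\nu(e^{\sigma\Ac}\eta)=e^\sigma\nu(\eta),\qquad\nabla e^{\sigma\Ac}=e^{-\sigma/2}e^{\sigma\Ac}\nabla .
\end{equation}

Let $d_1=\frac{2(p\mu+1)}{p+1}$ and $d_2=\frac{2(q+\mu)}{q+1}$, so that
\begin{equation}\label{d}
\kappa_id_{i+1}-\alpha_id_i=2\mu_i .
\end{equation}
For a symmetric matrix $A$, put $H_{A,i}(y)=y\cdot Ay-d_i\operatorname{tr}A$. By \eqref{d}, $\Ac H_A=0$. Define
$$P_0\eta=\nu(\eta)\one,\qquad P_1\eta=(\nu(\nabla\eta)\cdot y)\one,\qquad P_2\eta=H_{\frac12\nu(D^2\eta)},\qquad P_3=1-P_0-P_1-P_2 .$$

\begin{lemma}[Spectral decomposition]\label{l:spec}
The $P_j$ are complementary bounded projections on $X$, and they commute with $e^{\sigma\Ac}$. For $\sigma\ge0$,
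$$e^{\sigma\Ac}P_j=e^{(1-j/2)\sigma}P_j\quad(j=0,1,2),\qquad\|e^{\sigma\Ac}P_3\|\le Ce^{-\sigma/2}.$$
\end{lemma}

\begin{proof}
The functions $\one$, $y_k\one$ and $H_A$ are eigenfunctions of $\Ac$, with eigenvalues $1$, $\frac12$ and $0$. By \eqref{comm}, the functionals $\nu(D^j\cdot)$ are dual eigenfunctions with eigenvalues $1-\frac j2$. This proves everything except the last bound.

Let $\eta=P_3\eta$, $\|\eta\|\le1$ and $h=e^{\sigma\Ac}\eta$. It suffices to consider $\sigma\ge1$. By \eqref{mehler}, the derivatives of $e^{\Ac}\eta$ are $O(\jp y^4)$. Hence \eqref{mehler} and \eqref{comm} give
$$|D^kh|\le Ce^{(1-k/2)\sigma}\jp{e^{-\sigma/2}y}^4,\qquad 0\le k\le4 .$$
The case $k=0$ proves the bound in the region $|y|\ge e^{\sigma/2}$.

Let $J(\sigma)$ be the Taylor polynomial of $h$ of degree $2$ at $y=0$. Then
$$|h-J|\le Ce^{-\sigma/2}|y|^3\jp{e^{-\sigma/2}y}^4 ,$$
so it remains to show that $J=O(e^{-\sigma/2})$. For $j\le2$ we have $P_jJ=-P_j(h-J)=O(e^{-\sigma/2})$. Next, $\partial_\sigma J-\Ac J$ only involves $D^3h(0)$ and $D^4h(0)$, so it is $O(e^{-\sigma/2})$. On pairs of polynomials of degree at most $2$, the operator $\Ac$ is block triangular with respect to the degree. The block of degree $j$ has eigenvalues $1-\frac j2$ and $1-\frac j2-\kappa_1-\kappa_2<-1$. Counting dimensions, only eigenvalues of the second kind occur on the range of $P_3$. Therefore $P_3J=O(e^{-\sigma/2})$ as well.
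\end{proof}

\begin{lemma}[Projection of the quadratic term]\label{l:quad}
Let $q_A=(\beta_iH_{A,i+1}^2)_{i=1,2}$. Then $\frac12\nu(D^2q_A)=A^2/b$.
\end{lemma}

\begin{proof}
Let $m_i=\int y_1^2\nu_i\,dy$. Since $D^2(H_{A,i}^2)=8Ay\otimes Ay+4H_{A,i}A$,
$$\tfrac12\nu(D^2q_A)=\sum_i\beta_i\big[4m_iA^2+2(m_i-\pi_id_{i+1})(\operatorname{tr}A)A\big].$$
Apply $\nu((\Ac-1)\eta)=0$ to $\eta_i=\kappa_iy_1^2$. Here $((\Ac-1)\eta)_i=2\mu_i\kappa_i-2\beta_iy_1^2$, so $\sum\beta_im_i=\varpi(\mu_1+\mu_2)$. By \eqref{d},
$$\sum_i\beta_i\pi_id_{i+1}=\frac\varpi2\sum_i(\kappa_id_{i+1}-\alpha_id_i)=\varpi(\mu_1+\mu_2).$$
The trace terms cancel, and \eqref{ident} gives the result.
\end{proof}

For $j\in\{0,1,2\}$ and $K\ge2$, we introduce the projections and the open cones
$$\Pi_j=P_0+\dots+P_j,\qquad\Cc_j(K)=\{\eta\in X:\|\eta\|<K\|\Pi_j\eta\|\}.$$

\begin{definition}[Slow solutions and degenerate points]
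A solution of \eqref{eta} is \emph{$j$-slow} if $\|\eta(s)\|=O(e^{(5/8-j/2)s})$. It is \emph{$j$-fast} if $\|\eta(s)\|\ge ce^{(7/8-j/2)s}$ for some $c>0$ and all large $s$. A solution $\zeta$ of \eqref{lin} is slow or fast \emph{at $a$} if $\hat\zeta$ is.

For $g\in\Os$, a blowup point $a$ is \emph{degenerate} if $\partial_\omega w$ is $1$-slow at $a$ for some $\omega\ne0$.
\end{definition}

The $j$-slow solutions form a vector space. For Type I solutions, $\widehat{\partial_\omega w}=-e^{s/2}\partial_\omega\xi$ is $O(e^{s/2})$, so it is always $0$-slow.

\section{Proof of the genericity results assuming some technical propositions.}\label{s:gen}

\subsection{The technical propositions.}

\begin{proposition}[Stability of the ODE regime]\label{p:ode}\hfill

\noindent $(i)$ For every $\eps>0$ there is $\eps'>0$ such that $E(t_0)\le\eps'$ implies $g\in\Os$ and
$$E(t)\le\eps,\qquad 1\le\frac{T-t}{\rho(t)}\le1+\eps\qquad\text{for }t_0\le t<T.$$
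In particular, $\Os$ is open and $T$ is continuous on $\Os$.

\noindent $(ii)$ Let $0<r_0\le\frac18$. If $E(t_0)$ is small enough in terms of $r_0$, and $r(x_0,t_0)\le r_0$, then for $t_0\le t<T$,
$$r(x_0,t)\le3r_0,\qquad[w(x,t)]\le\frac{C}{T-t_0}\quad\text{for }|x-x_0|\le\tfrac12\sqrt{T-t_0}.$$

\noindent $(iii)$ Let $\delta>0$. If $E(t_0)$ is small enough in terms of $\delta$, and $a$ is a blowup point, then for $s\ge-\log(T-t_0)$,
$$|\Phi_i|\le(1+\delta)\gamma_i\ \text{ on }\RN,\qquad|\Phi_i-\gamma_i|\le\delta\ \text{ for }|y|\le1/\delta .$$
\end{proposition}

\begin{proposition}[Almost every shift is of ODE type]\label{p:ae}
Let $g\in L^\infty\times L^\infty$. For almost every $\lambda$, the derivative $\frac{d}{d\lambda}T(g+\lambda\one)$ exists and is not zero. Moreover, $g+\lambda\one\in\Os$ if it is negative, and $g+\lambda\one\in-\Os$ if it is positive.
\end{proposition}

\begin{proposition}[Invariant cones]\label{p:cone}
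Let $j\in\{0,1,2\}$ and let $\eta$ solve \eqref{eta}.

\noindent $(i)$ For each $K\ge2$ there are $L,\delta>0$ with the following property. If the coefficients are $\delta$-admissible on $[s_0,s_1]$, $s_1-s_0\ge L$ and $\eta(s_0)\in\Cc_j(K)$, then
$$\|(1-\Pi_j)\eta(s_1)\|\le K^{-1}\|\Pi_j\eta(s_1)\|,\qquad\|\Pi_j\eta(s_1)\|\ge e^{(7/8-j/2)(s_1-s_0)}\|\Pi_j\eta(s_0)\|.$$
In particular, $\eta(s_1)\in\Cc_j(2)$.

\noindent $(ii)$ Suppose that, for every $\delta>0$, the coefficients are $\delta$-admissible for large $s$. Then either $\eta$ is $j$-fast and $(1-\Pi_j)\eta=o(\|\eta\|)$, or $\eta$ is $j$-slow and $\Pi_j\eta=o(\|\eta\|)$.
\end{proposition}

\begin{proposition}[Nondegeneracy and the profile]\label{p:prof}
We have $g\in\Gs$ if and only if $g\in\Os_c$ and $w$ has exactly one blowup point, which is nondegenerate. In that case, $(i)$--$(iii)$ of Theorem \ref{th1} hold.
\end{proposition}

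\begin{proposition}[Persistence]\label{p:pers}
The set $\Os_c$ is open. Let $g\in\Os_c$.

\noindent $(i)$ Any neighborhood of the blowup set of $w$ contains the blowup set for all data close enough to $g$.

\noindent $(ii)$ Let $a$ be a nondegenerate blowup point of $w$. There is a ball centered at $a$ in which, for all data close enough to $g$, there is at most one blowup point, and this point is nondegenerate.
\end{proposition}

Theorem \ref{th3} follows immediately from Propositions \ref{p:ode} and \ref{p:ae}.

We record two consequences of Propositions \ref{p:ode} and \ref{p:cone}. Fix $g\in\Os$, and consider solutions with data near $g$, each written in the similarity variables of its own blowup time and of one of its blowup points. By Proposition \ref{p:ode}, the coefficients of their linearizations and of their differences are $\delta$-admissible after a time which is uniform near $g$. So there are a neighborhood of $g$ and numbers $s_*$, $L$ such that, for all these equations and $j=0,1$,
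\begin{equation}\label{trap}
\eta(s_0)\in\Cc_j(2)\text{ for some }s_0\ge s_*\ \Longrightarrow\ \eta\text{ is $j$-fast, and }\eta(s)\in\Cc_j(2)\text{ for }s\ge s_0+L.
\end{equation}
In particular, the difference of two such solutions of \eqref{xi}, being bounded, never lies in $\Cc_1(2)$ for $s\ge s_*$.

Secondly, let $a$ be nondegenerate. By Proposition \ref{p:cone}$(ii)$, each $\widehat{\partial_\omega w}$ with $|\omega|=1$ enters the open cone $\Cc_1(2)$ after time $s_*$. By \eqref{trap} and compactness of the sphere, there is $s_1\ge s_*$ such that
\begin{equation}\label{allomega}
\widehat{\partial_\omega w}(s)\in\Cc_1(2)\qquad\text{for all }\omega\ne0\text{ and }s\ge s_1 .
\end{equation}

\subsection{Reduction to a finite-dimensional problem.}

\begin{lemma}[Variation of a blowup point]\label{l:tan}
Let $g\in\Os$ and let $a$ be a blowup point. Let $h_n\downarrow0$, and let $a_n$ be a blowup point for the data $g_n$. Assume that
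$$\frac{1}{h_n}\big(g_n-g,\ a_n-a,\ T(g_n)-T\big)\to(\phi,\dot a,\dot T)\quad\text{in }(L^\infty)^2\times\RN\times\R .$$
Then $\zeta=\zeta_\phi+\dot a\cdot\nabla w+\dot T\partial_tw$ is $1$-slow at $a$.
\end{lemma}

\begin{proof}
Let $\xi^n$ be associated with $(g_n,a_n)$. For fixed $s\ge s_*$, we have $(\xi-\xi^n)(s)/h_n\to\hat\zeta(s)$ uniformly in $y$. These functions lie outside the open cone $\Cc_1(2)$, by \eqref{trap}. So $\hat\zeta(s)\notin\Cc_1(2)$ for all $s\ge s_*$, and Proposition \ref{p:cone}$(ii)$ shows that $\hat\zeta$ is $1$-slow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By Proposition \ref{p:prof} and Theorem \ref{th2}, it suffices to show that $\Gs\cup(-\Gs)$ is dense. We make a finite number of arbitrarily small perturbations of given data, which we denote by $g$ at each stage.

\smallskip
\noindent\textbf{Step 1: Entering $\Os$.} By Proposition \ref{p:ae} and a change of sign, we may assume that $g\in\Os$ and that $T(g+\eps\one)<T(g)$ for small $\eps>0$.

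\smallskip
\noindent\textbf{Step 2: Entering $\Os_c$.} Fix $\chi\in C_c^\infty(\RN)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Let $w^R$ be the solution with data $g_R=g+\eps\chi(\cdot/R)\one$. For small $\eps$, Proposition \ref{p:ode}$(i)$ gives $g_R\in\Os$ and $[w^R]\le C/(T(g_R)-t)$, uniformly in $R$.

Suppose that $T(g_R)\ge T(g)$ along a sequence $R\to\infty$. Then these $w^R$ are uniformly bounded up to time $T(g+\eps\one)$. Before that time they converge pointwise to the solution with data $g+\eps\one$, which is unbounded. This is impossible.

So we can fix $R$ with $T(g_R)<T(g)$. The solution $w$ is bounded on $[0,T(g_R)]$, and $w^R(t)-w(t)\to0$ as $|x|\to\infty$ for each $t<T(g_R)$. At a time $t_0$ close to $T(g_R)$, the solution $w^R$ therefore satisfies $r(x,t_0)\le\frac18$ for all large $|x|$. Proposition \ref{p:ode}$(ii)$ gives $g_R\in\Os_c$.

\smallskip
\noindent\textbf{Step 3: Removing the degenerate points.} Now $g\in\Os_c$. Let $a$ be a blowup point. The functions $\one,y_1\one,\dots,y_N\one$ span the range of $\Pi_1$, and they are limits in $X$ of compactly supported functions. By Lemma \ref{A:control}, there are $N+1$ functions in $(C_c^\infty)^2$ such that every nontrivial linear combination $\phi$ of them satisfies $\hat\zeta_\phi(s_*)\in\Cc_1(2)$. This property persists when $g$ and $a$ vary slightly.

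The blowup set is compact, so Proposition \ref{p:pers}$(i)$ and \eqref{trap} yield $\phi_1,\dots,\phi_n\in(C_c^\infty)^2$ and $\theta_0>0$ with the following property. Write $\theta\cdot\phi=\sum\theta_k\phi_k$. For $|\theta|<\theta_0$ and any blowup point $a$ of the solution with data $g+\theta\cdot\phi$, there is a subspace $F\subset\R^n$ of dimension $N+1$ such that $\zeta_{\dot\theta\cdot\phi}$ is $1$-fast at $a$ for all $\dot\theta\in F\setminus\{0\}$.

Let $S$ be the set of triples $(\theta,a,T)$ such that $|\theta|<\theta_0$, $T=T(g+\theta\cdot\phi)$, and $a$ is a degenerate blowup point of the corresponding solution $w$. At such a triple, consider the vector space
$$\mathcal K=\big\{(\dot\theta,\dot a,\dot T)\in\R^n\times\RN\times\R:\ \zeta_{\dot\theta\cdot\phi}+\dot a\cdot\nabla w+\dot T\partial_tw\text{ is $1$-slow at }a\big\}.$$
It meets $F\times\{0\}\times\{0\}$ trivially, so $\dim\mathcal K\le n$. It contains a nonzero vector $(0,\omega,0)$, because $a$ is degenerate. By Lemma \ref{l:tan}, it contains all tangent directions of $S$ at this point. Lemma \ref{A:sard} shows that the projection of $S$ to the $\theta$ variable has measure zero.

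We may therefore assume that all blowup points of $w$ are nondegenerate. By Proposition \ref{p:pers}, they are isolated, so they form a finite set $\{a_1,\dots,a_k\}$. Moreover, all nearby solutions have only nondegenerate blowup points, with at most one near each $a_l$ and none elsewhere.

\smallskip
\noindent\textbf{Step 4: Keeping one point.} Suppose that $k\ge2$. We show that a small perturbation decreases $k$.

Let $\psi\in C_c^\infty(\RN)$ be equal to $1$ near $a_1$ and to $0$ near $a_2$. At both points, $e^{-s}\widehat{\partial_tw}(s)\to\one$ in $X$, by Proposition \ref{p:ode}$(iii)$. Fix a small $\eps>0$ and a large $s_0\ge s_*$. Use Lemma \ref{A:control} to approximate $\psi\,\partial_tw$ at time $T-e^{-s_0}$ by $\zeta_\phi$, with $\phi\in(C_c^\infty)^2$. We obtain, up to errors of norm at most $\eps$,
\begin{equation}\label{two}
e^{-s_0}\widehat{\partial_tw}(s_0)\approx\one\text{ at }a_1\text{ and }a_2,\qquad e^{-s_0}\hat\zeta_\phi(s_0)\approx\one\text{ at }a_1,\qquad e^{-s_0}\hat\zeta_\phi(s_0)\approx0\text{ at }a_2 .
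\end{equation}

Assume that, along a sequence $\theta_n\downarrow0$, the data $g+\theta_n\phi$ have blowup points $a_1^n\to a_1$ and $a_2^n\to a_2$. Let $T_n$ be their blowup times. Normalize $(\theta_n,a_1^n-a_1,a_2^n-a_2,T_n-T)$ and pass to a limit $(\dot\theta,\dot a_1,\dot a_2,\dot T)\neq0$. By Lemma \ref{l:tan},
$$\dot\theta\zeta_\phi+\dot T\partial_tw+\dot a_l\cdot\nabla w\ \text{ is $1$-slow at }a_l,\qquad l=1,2.$$
Hence $\dot\theta\zeta_\phi+\dot T\partial_tw$ is $0$-slow at both points. By \eqref{trap}, it lies outside $\Cc_0(2)$ at time $s_0$. Then \eqref{two} gives
$$|\dot\theta+\dot T|+|\dot T|\le C\eps(|\dot\theta|+|\dot T|),$$
so $\dot\theta=\dot T=0$ if $\eps$ is small. Nondegeneracy now gives $\dot a_1=\dot a_2=0$, a contradiction.

Thus $g+\theta\phi$ has fewer than $k$ blowup points for small $\theta>0$. It has at least one, since it belongs to $\Os_c$. After finitely many such steps we have $k=1$, and $g\in\Gs$ by Proposition \ref{p:prof}.
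\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
$(i)$ Steps 3 and 4 only use perturbations in $C_c^\infty$. So it suffices to approximate $g$ by data in $(\Os_c\cup-\Os_c)\cap(C_0)^2$.

Choose a small $\lambda$ such that both $g\pm\lambda\one$ lie in $\Os\cup(-\Os)$. By comparison, one of them has blowup time at most $T(g)$. After changing the signs of $g$ and $\lambda$ if necessary, we have $g'=g+\lambda\one\in\Os$ and $T(g')\le T(g)$. As $\lambda$ is small, the spatially constant solutions with data $\lambda'\one$, $|\lambda'|\le|\lambda|$, are bounded by $1$ on $[0,T(g)]$.

Let $w'$ and $w^R$ have data $g'$ and $g_R=g+\lambda\chi(\cdot/R)\one$, with $\chi$ as in Step 2. Fix $t_1<T(g')$ close to $T(g')$. Since $w^R$ lies between $w$ and $w'$, it is bounded on $[0,t_1]$ uniformly in $R$. Let $R_n\to\infty$. Then $w^{R_n}(t_1)\to w'(t_1)$ in $C^1_{loc}$. If $|x_n|\to\infty$, a subsequence of $w^{R_n}(x_n+\cdot,t_1)$ converges in $C^1_{loc}$ to a constant bounded by $1$. With obvious notation, it follows that
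$$\limsup_{R\to\infty}E^R(t_1)\le E'(t_1)+C\rho'(t_1)^{\min\alpha_i}.$$
The right-hand side is small, so $g_R\in\Os$ for large $R$. Since $w^R(t)$ vanishes at infinity, Proposition \ref{p:ode}$(ii)$ gives $g_R\in\Os_c$.

If $g\ge0$, take $\lambda>0$ and add to $g_R$ a small, strictly positive element of $(C_0)^2$. This is allowed because $\Os_c$ is open. Small perturbations in $C_c^\infty$ then preserve positivity.

$(ii)$ Equation \eqref{scalar} is the case $p=q$, $\mu=1$, $u_0=v_0$ of \eqref{PS}. We only need to check that all perturbations can be chosen with equal components. This is clear in Steps 1 and 2 and in part $(i)$. In Steps 3 and 4, the functions to be approximated have equal components, and Lemma \ref{A:control} holds with the same proof for the scalar linearized equation.
\end{proof}

\section{Proof of the technical results.}\label{s:tech}

\subsection{A Liouville theorem.}
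In this subsection, $W$ is a nonnegative solution of \eqref{sys} on $\RN\times(-\infty,-1]$ with $|t|[W]\le M$. Parabolic estimates give
$$|D^kW_i|\le C_M|t|^{-\alpha_i-k/2}\quad(k\le3),\qquad|\partial_tW_i|\le C_M|t|^{-\kappa_i}.$$
By the strong maximum principle and uniqueness, either $W\equiv0$, or both components are positive and smooth. The word \emph{supersolution} refers to the linearization \eqref{lin} at $W$. Fix $r_*>0$ such that $p_ir_*^{(p_i-1)\alpha_{i+1}}\le1$ for $i=1,2$, and let
$$\Omega=\{(x,t):|t|[W(x,t)]\ge r_*\}.$$

\begin{lemma}[Inside and outside $\Omega$]\label{l:omega}\hfill

\noindent $(i)$ On $\Omega$, $W_i\ge c_M|t|^{-\alpha_i}$ for $i=1,2$, where $c_M>0$ does not depend on $W$.

\noindent $(ii)$ If a supersolution $G$ satisfies $G_i\ge-C|t|^{-\kappa_i}$ everywhere and $G\ge0$ on $\Omega$, then $G\ge0$ everywhere.
\end{lemma}

\begin{proof}
If $(i)$ fails, rescale the offending points to $(0,-1)$ and pass to the limit. We get a nonnegative solution with one component vanishing at $(0,-1)$ and the other not. This contradicts the strong maximum principle.

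By \eqref{ident} and the choice of $r_*$, the function $B_i=\gamma_i|t|^{-\alpha_i}$ is a supersolution outside $\Omega$. For $\eps>0$, we have $G+\eps B\ge0$ on $\Omega$, and also for all sufficiently negative $t$, since $\kappa_i>\alpha_i$. Lemma \ref{A:comp} gives $G+\eps B\ge0$ everywhere. Letting $\eps\to0$ proves $(ii)$.
\end{proof}

\begin{proposition}[Liouville theorem]\label{p:liou}
Assume that there is a supersolution $Z\ge0$ such that $Z_i\ge c|t|^{-\kappa_i}$ on $\Omega$, for some $c>0$. Then $W=\Wb^\ell$ for some $\ell\in(-1,\infty]$.
\end{proposition}

\begin{proof}
We may assume $W>0$. Fix a unit vector $\omega$. Since $f_i$ is convex on $(0,\infty)$, the function $\partial_\omega^2W$ is a supersolution. Let $k$ be the least nonnegative number such that
$$G=kZ+\partial_\omega^2W\ge0\quad\text{on }\Omega .$$
It is finite, and $G\ge0$ everywhere by Lemma \ref{l:omega}$(ii)$.

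Suppose that $k>0$. Choose $i$ and $(x_n,t_n)\in\Omega$ such that $-\partial_\omega^2W_i/Z_i\to k$ at these points. Let $W^n=W^{x_n,0,|t_n|}$, and rescale $Z$ and $G$ in the same way, with the exponents $\kappa_i$ in place of $\alpha_i$. At $(0,-1)$ we have $Z_i^n\ge c$, and $\partial_\omega^2W_i^n$ is bounded. Hence $Z^n_i(0,-1)$ is bounded, and
$$G_i^n(0,-1)\to0,\qquad\limsup_n\partial_\omega^2W_i^n(0,-1)\le-kc .$$
Now $G_i^n$ is a nonnegative supersolution of the heat equation with diffusivity $\mu_i$, and $G_i^n\ge\partial_\omega^2W_i^n$. So for $t<-1$,
$$\Big(e^{\mu_i(-1-t)\Delta}\big(\partial_\omega^2W_i^n(t)\big)_+\Big)(0)\le G_i^n(0,-1)\to0 .$$
A limit $W^\infty$ of $W^n$ therefore satisfies $\partial_\omega^2W_i^\infty\le0$ for $t<-1$. A bounded concave function on a line is constant. Thus $\partial_\omega^2W_i^\infty=0$ for $t<-1$, and by continuity for $t=-1$. This is a contradiction.

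Hence $k=0$, so $W$ is convex and bounded on every line, and does not depend on $x$. The quantity $W_1^{q+1}/(q+1)-W_2^{p+1}/(p+1)$ is then constant in time, and it tends to $0$ as $t\to-\infty$. Its zero set in the positive quadrant is a single orbit, that of $\Wb^\ell$.
\end{proof}

\subsection{Stability of the ODE regime.}

\begin{lemma}[Evolution over one time scale]\label{l:step}
Let $w^n$ be solutions with $\rho_n(0)=1$ and $E_n(0)\to0$. Then $\rho_n(t)\to1-t$ and $E_n(t)\to0$, locally uniformly on $[0,1)$. If $r_n(x_n,0)\to r$, then $w^n(x_n+\cdot,\cdot)\to\Wb^{1/r}$ locally uniformly on $\RN\times[0,1)$.
\end{lemma}

\begin{proof}
By \eqref{rho}, $[w^n]\le1/(1-t)$. Since $\nabla w^n$ solves \eqref{lin}, it tends to $0$ uniformly on $\RN\times[0,\sigma]$ for each $\sigma<1$. The data $w^n(x_n+\cdot,0)$ converge locally uniformly to $\Wb^{1/r}(0)$. The difference of the two solutions solves a linear system with bounded coefficients, which gives the last assertion. Applying it with $r=1$ gives $\rho_n(t)\to1-t$. Applying it to arbitrary $x_n$ gives $E_n(t)\to0$.
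\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ode}]
By Lemma \ref{l:step} and scaling, there is $\eps_0>0$ such that $E(t)\le\eps_0$ implies
$$\rho\le2\rho(t)\ \text{ on }[t,t+\tfrac12\rho(t)],\qquad\rho\big(t+\tfrac12\rho(t)\big)\le\tfrac23\rho(t).$$
We iterate and sum a geometric series. If $E\le\eps_0$ on $[t,t')$, where $t'\le T$, we obtain
\begin{equation}\label{geom}
t'-t\le\tfrac32\rho(t),\qquad\rho\le2\rho(t)\ \text{ on }[t,t').
\end{equation}

\smallskip
\noindent\textbf{Step 1: Improvement of $E$.} We claim that, after decreasing $\eps_0$, any sequence of solutions satisfies
\begin{equation}\label{improve}
E_n\le\eps_0\text{ on }[0,t_n]\ \text{ and }\ t_n/\rho_n(t_n)\to\infty\quad\Longrightarrow\quad E_n(t_n)\to0 .
\end{equation}
Take any points $x_n$, and rescale so that $(x_n,t_n)$ becomes $(0,-1)$ and $\rho_n(-1)=1$. By \eqref{rho} and \eqref{geom}, $|t|/4\le\rho_n(t)\le|t|$ on intervals which exhaust $(-\infty,-1]$. Any limit $W$ satisfies
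$$|t|[W]\le4,\qquad W_i\ge-C\eps_0|t|^{-\alpha_i},\qquad|\nabla W_i|\le C\eps_0|t|^{-\alpha_i-1/2},$$
with $C$ independent of $\eps_0$.

If $\eps_0$ is small, then $W(t_1)\ge-\Wb^{|t_1|}(t_1)$ for every $t_1\le-1$. Comparing for $t\geq t_1$ and letting $t_1\to-\infty$, we get $W\ge0$. Interpolation with the bound for $D^3W$ gives $|\Delta W_i|\le C\eps_0^{1/2}|t|^{-\kappa_i}$. For small $\eps_0$, the equation and Lemma \ref{l:omega}$(i)$ then give $\partial_tW_i\ge c|t|^{-\kappa_i}$ on $\Omega$. By Lemma \ref{l:omega}$(ii)$, $\partial_tW\ge0$ everywhere. Proposition \ref{p:liou}, with $Z=\partial_tW$, shows that $W=\Wb^\ell$. As the $x_n$ were arbitrary, \eqref{improve} follows.

\smallskip
\noindent\textbf{Step 2: Proof of $(i)$.} Let $\eps\le\eps_0$. Suppose that there are solutions with $\rho_n(0)=1$ and $E_n(0)\to0$ such that $E_n$ reaches the value $\eps$ at a first time $t_n$. By Lemma \ref{l:step}, $\liminf t_n\ge1$. By \eqref{geom}, $\limsup\rho_n(t_n)\le2(1-\sigma)$ for every $\sigma<1$, so $\rho_n(t_n)\to0$. This contradicts \eqref{improve}.

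Hence $E\le\eps$ on $[t_0,T)$ if $E(t_0)$ is small. Then $T<\infty$ by \eqref{geom}, and $E(t)\to0$ by \eqref{improve}. For $\sigma<1$, \eqref{geom} also gives
$$T-t\le\sigma\rho(t)+\tfrac32\rho\big(t+\sigma\rho(t)\big).$$
By Lemma \ref{l:step}, the right-hand side is at most $(1+\eps)\rho(t)$ when $\sigma$ is close to $1$ and $E(t)$ is small. Openness of $\Os$ and continuity of $T$ follow from the continuity of $E(t_0)$ and $\rho(t_0)$ with respect to $g$, with $t_0$ close to $T$.

\smallskip
\noindent\textbf{Step 3: Proof of $(ii)$.} In the setting of Lemma \ref{l:step},
\begin{equation}\label{rlim}
r_n(x_n,\sigma)\to\frac{(1-\sigma)r}{1-\sigma r}.
\end{equation}
So if $E(t)$ is small and $r(x,t)\le2r_0$, then $r(x,\cdot)\le3r_0$ on $[t,t+\frac12\rho(t)]$, and $r(x,\cdot)\le2r_0$ at the end of this interval. By $(i)$, this can be iterated up to time $T$. By the gradient term in $E(t_0)$, it applies to all $x$ with $|x-x_0|\le\sqrt{T-t_0}$.

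Rescale so that $x_0=0$, $t_0=-1$ and $T=0$. We have shown that $r\le3r_0$ on $\overline B_1\times[-1,0)$, and so $|t|[w]\le\frac23$ there. The conclusion is now a variant of the threshold criterion of \cite{GK}. Put
$$h=|t|+\delta(1-|x|^2)^2,\qquad\bar w_i=\gamma_i\big(\tfrac54h\big)^{-\alpha_i}.$$
Since $|\nabla h|^2\le16\delta h$ and $|\Delta h|\le C\delta$ in $B_1$,
$$\partial_t\bar w_i-\mu_i\Delta\bar w_i=\tfrac54\Big(1+\mu_i\Delta h-\mu_i\kappa_i\frac{|\nabla h|^2}{h}\Big)\bar w_{i+1}^{p_i}\ge\bar w_{i+1}^{p_i}$$
for a small fixed $\delta\le\frac15$. On the parabolic boundary, $|w_i|\le\bar w_i$. Hence $|w_i|\le\bar w_i$ inside, and $\bar w$ is bounded for $|x|\le\frac12$.

\smallskip
\noindent\textbf{Step 4: Proof of $(iii)$.} The first bound follows from $(i)$. For the second, in view of $(i)$, it suffices to show that $r(a,t)$ is close to $1$ whenever $E(t)$ is small. Otherwise there is a sequence as in Lemma \ref{l:step} in which the $x_n$ are blowup points and $r<1$. By \eqref{rlim}, $r_n(x_n,\sigma)<\frac18$ for some $\sigma<1$ and large $n$. This contradicts $(ii)$.
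\end{proof}

\subsection{Almost every shift is of ODE type.}

\begin{proof}[Proof of Proposition \ref{p:ae}]
Let $w^\lambda$ be the solution with data $g+\lambda\one$, and let $T(\lambda)$ be its maximal time.

\smallskip
\noindent\textbf{Step 1: The function $T(\lambda)$.} Let $\lambda_1<\lambda_2$ and $D=w^{\lambda_2}-w^{\lambda_1}\ge0$. Then
$$\partial_tD_i-\mu_i\Delta D_i\ge2^{1-p_i}D_{i+1}^{p_i},\qquad D(0)=(\lambda_2-\lambda_1)\one .$$
Comparison with the corresponding ODE shows that $D$ cannot be global. So $T(\lambda)=\infty$ for at most one $\lambda$. By comparison, $T(\lambda)\ge\min(T(\lambda_1),T(\lambda_2))$ for $\lambda_1<\lambda<\lambda_2$. Hence $T$ is monotone on each of two complementary intervals, and is differentiable almost everywhere.

We fix a point of differentiability, which we may take to be $\lambda=0$, and write $w=w^0$, $T=T(0)$.

\smallskip
\noindent\textbf{Step 2: A differential inequality in $\lambda$.} The function $z=\partial_\lambda w^\lambda$ solves the linearization at $w^\lambda$, and $z\ge\one$. Choose a small $t_0>0$ such that $\partial_tw^\lambda(t_0)$ and $\Delta w^\lambda(t_0)$ are bounded uniformly for $|\lambda|\le1$. By comparison,
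$$|\partial_tw_i^\lambda|\le C_0z_i\qquad\text{for }t_0\le t<T(\lambda).$$
Choose $C_1>C_0/\min\mu_i$ such that $G=\Delta w^\lambda+C_1z$ is nonnegative at time $t_0$. At any later point where $G_i<0$,
$$f_i(w_{i+1}^\lambda)=\partial_tw_i^\lambda-\mu_i\Delta w_i^\lambda>(\mu_iC_1-C_0)z_i>0 .$$
So $w_{i+1}^\lambda>0$ near this point. There $f_i$ is smooth and convex, $G_i$ is of class $C^{2,1}$, and
$$\partial_tG_i-\mu_i\Delta G_i=f_i'(w_{i+1}^\lambda)G_{i+1}+f_i''(w_{i+1}^\lambda)|\nabla w_{i+1}^\lambda|^2\ge f_i'(w_{i+1}^\lambda)G_{i+1}.$$
Lemma \ref{A:comp} gives $G\ge0$. The same argument for $-w^\lambda$ gives $|\Delta w_i^\lambda|\le C_1z_i$. From the equation we conclude that
\begin{equation}\label{key}
\partial_\lambda w_i^\lambda\ge c\,|w_{i+1}^\lambda|^{p_i}\qquad\text{for }|\lambda|\le1,\quad t_0\le t<T(\lambda),
\end{equation}
with a constant $c>0$.

\smallskip
\noindent\textbf{Step 3: The Type I bound.} Let $L>|T'(0)|$. For $t$ close to $T$, we have $T(\lambda)>t$ whenever $|\lambda|<(T-t)/L$. Apply Lemma \ref{A:ode} to $\lambda\mapsto w^\lambda(x,t)$. We get
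\begin{equation}\label{typeI}
[w^\lambda(x,t)]\le\frac{CL}{T-t}\qquad\text{for }x\in\RN,\quad|\lambda|\le\frac{T-t}{2L},
\end{equation}
where $C$ does not depend on $L$. By \eqref{rho}, $CL\ge1$. Hence $T'(0)\ne0$.

By symmetry, assume that $T'(0)<0$. Then $T(\lambda')>T$ for some $\lambda'<0$. So $w\ge w^{\lambda'}$ is bounded from below on $[0,T)$.

\smallskip
\noindent\textbf{Step 4: The blowup limits.} Let $x_n\in\RN$, $\tau_n\to0$ and $\lambda_n=\tau_n/(2L)$. By \eqref{typeI}, along a subsequence, $w^{x_n,T,\tau_n}$ and $(w^{\lambda_n})^{x_n,T,\tau_n}$ converge on $\{t\le-1\}$ to solutions $W$ and $\widetilde W$. They satisfy $0\le W\le\widetilde W$ and $|t|[\widetilde W]\le CL$.

Integrate \eqref{key} over $[0,\lambda_n]$, using $w^\lambda\ge w$. This gives $w_i^{\lambda_n}-w_i\ge c\lambda_n(w_{i+1})_+^{p_i}$. After rescaling, $Z=\widetilde W-W$ satisfies
$$Z_i\ge\frac{c}{2L}W_{i+1}^{p_i}.$$
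By Lemma \ref{l:omega}$(i)$, $Z_i\ge c'|t|^{-\kappa_i}$ on $\Omega$. By convexity of $f_i$ on $[0,\infty)$, $Z$ is a supersolution of the linearization at $W$. Proposition \ref{p:liou} gives $W=\Wb^\ell$, and Remark \ref{r:crit} gives $g\in\Os$.
\end{proof}

\subsection{Dynamics of the linearized system.}

\begin{lemma}[Weighted bound]\label{l:bar}
Let $k\ge2$, and let $\eta$ solve \eqref{eta} with $0\le c_i\le\kappa_i+\delta$. If $|\eta_i(y,s)|\le\jp y^k$ for $i=1,2$, then
$$|\eta_i(y,s+\sigma)|\le C_k\,e^{(1+\delta)\sigma}\jp{e^{-\sigma/2}y}^k\qquad\text{for }\sigma\ge0 .$$
\end{lemma}

\begin{proof}
Let $\psi=1+e^{-\sigma}|y|^2+K(1-e^{-\sigma})$. Then
$$(\partial_\sigma+\tfrac12y\cdot\nabla)\psi=Ke^{-\sigma},\qquad\Delta\psi^{k/2}\le k(N+k)e^{-\sigma}\psi^{k/2-1}.$$
Since $c_i-\alpha_i\le1+\delta$, the function $e^{(1+\delta)\sigma}\psi^{k/2}\one$ is a supersolution of \eqref{eta} for large $K$. We conclude by Lemma \ref{A:comp}, applied in the original variables.
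\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cone}]
We first show that there is $C$ such that, for every $L$ and all $\delta\le\delta(L)$, $\delta$-admissible coefficients give
\begin{equation}\label{pert}
\|\eta(s+\sigma)-e^{\sigma\Ac}\eta(s)\|\le Ce^{-\sigma}\|\eta(s)\|\qquad\text{for }0\le\sigma\le2L .
\end{equation}
Normalize $\|\eta(s)\|=1$, and take $\delta\le1/L$. For $|y|\ge e^{\sigma/2}$, Lemma \ref{l:bar} bounds each of the two terms by $Ce^{-\sigma}|y|^4$. For $|y|\le e^{\sigma/2}\le e^L$, we use Duhamel's formula. Since $|c_i-\kappa_i|\le C\delta\jp y$, the source $(c_i-\kappa_i)\eta_{i+1}$ is bounded by $C_L\delta\jp y^5$. So the difference is at most $C_L'\delta$ in this region. This proves \eqref{pert}.

Together with Lemma \ref{l:spec}, it gives, for $0\le\sigma\le2L$ and with $C$ independent of $L$,
\begin{align}
\|\Pi_j\eta(s+\sigma)\|&\ge C^{-1}e^{(1-j/2)\sigma}\|\Pi_j\eta(s)\|-Ce^{(1/2-j/2)\sigma}\|\eta(s)\|,\label{up}\\
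\|(1-\Pi_j)\eta(s+\sigma)\|&\le Ce^{(1/2-j/2)\sigma}\|\eta(s)\|.\label{down}
\end{align}
If $L$ is large in terms of $K$, these two inequalities imply $(i)$ when $L\le s_1-s_0\le2L$. The general case follows by iteration, because $\Cc_j(2)\subset\Cc_j(K)$.

We turn to $(ii)$. Suppose that, for some $K$, we have $\eta(s)\in\Cc_j(K)$ for arbitrarily large $s$. By $(i)$, $\eta$ is $j$-fast and lies in $\Cc_j(2)$ for all large $s$. Applying $(i)$ with arbitrarily large $K$ then gives $(1-\Pi_j)\eta=o(\|\eta\|)$.

Otherwise $\Pi_j\eta=o(\|\eta\|)$. For a large fixed $L$ and all large $s$, \eqref{down} then gives
$$\|\eta(s+L)\|\le2\|(1-\Pi_j)\eta(s+L)\|\le e^{(5/8-j/2)L}\|\eta(s)\| .$$
With Lemma \ref{l:bar} for the intermediate times, this shows that $\eta$ is $j$-slow.
\end{proof}

\subsection{The profile at a nondegenerate point.}

\begin{proof}[Proof of Proposition \ref{p:prof}]
Suppose first that $g\in\Gs$. The blowup is of Type I. If $\tau_n\to0$ and
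$$\frac{|x_n-a|^2}{\tau_n|\log\tau_n|}\to K^2\in[0,\infty],$$
the definition of $\Gs$ gives
\begin{equation}\label{lims}
w^{x_n,T,\tau_n}\to\Wb^{\,bK^2}\quad\text{locally uniformly on }\{t<0\}.
\end{equation}
So $g\in\Os$, by Remark \ref{r:crit}. Outside any neighborhood of $a$, $r(x,t)\to0$ uniformly. By Proposition \ref{p:ode}$(ii)$, $g\in\Os_c$ and $a$ is the only blowup point.

If $a$ were degenerate, then $\|\partial_\omega\xi(s)\|=O(e^{-3s/8})$ for some unit vector $\omega$. This gives $\xi(\sqrt s\,\omega,s)-\xi(0,s)\to0$, which contradicts the profile. So $a$ is nondegenerate.

Conversely, let $g\in\Os_c$ have a single blowup point $a$, which is nondegenerate. We prove $(i)$--$(iii)$ of Theorem \ref{th1}. By Proposition \ref{p:ode}$(iii)$, part $(i)$ holds, $\xi$ is bounded, and $\|\xi(s)\|\to0$. Put $A(s)=\frac12\nu(D^2\xi(s))$. By \eqref{xi} and \eqref{comm},
\begin{equation}\label{Aode}
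A'=-\tfrac12\nu\big(D^2Q(\xi)\big).
\end{equation}

\smallskip
\noindent\textbf{Step 1: The null mode dominates.} Fix $K\ge2$. By \eqref{allomega} and Proposition \ref{p:cone}$(i)$, for large $s$ and all $\omega$,
$$\|(1-\Pi_1)\partial_\omega\xi\|\le K^{-1}\|\Pi_1\partial_\omega\xi\| .$$
Moreover $\partial_\omega\xi(s)\notin\Cc_0(K)$ for large $s$ and all $\omega$, since otherwise $\partial_\omega w$ would be $0$-fast. As $P_1\partial_\omega\xi=\partial_\omega H_A$, we obtain
\begin{equation}\label{dom1}
\partial_\omega\xi=\partial_\omega H_A+o(|A\omega|)\quad\text{in }X,\text{ uniformly for }|\omega|=1 .
\end{equation}
In particular, $A$ is invertible for large $s$. Also $|A|\ge ce^{-s/8}$, because $\partial_\omega w$ is $1$-fast.

The function $\xi$ is the difference of the solutions $\xi$ and $0$ of \eqref{xi}, so Proposition \ref{p:cone}$(ii)$ applies to it. It is bounded, hence $1$-slow. By the lower bound on $|A|$, it is not $2$-slow. Therefore
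\begin{equation}\label{dom2}
\xi=H_A+o(|A|)\quad\text{in }X.
\end{equation}

\smallskip
\noindent\textbf{Step 2: The equation for the null mode.} We have $\partial_\omega Q_i(\xi)=(2\beta_i\xi_{i+1}+O(|\xi|^2))\partial_\omega\xi_{i+1}$. By \eqref{dom1} and \eqref{dom2},
$$\partial_\omega Q(\xi)=\partial_\omega q_A+o(|A||A\omega|)\jp y^{12}.$$
Then \eqref{Aode} and Lemma \ref{l:quad} give $A'\omega=-A^2\omega/b+o(|A||A\omega|)$, uniformly in $\omega$.

Let $\lambda_-\le\lambda_+$ be the extreme eigenvalues of $A$. They are locally Lipschitz and do not vanish. At almost every $s$, each has derivative $\omega\cdot A'\omega$ for some corresponding unit eigenvector $\omega$. Hence
\begin{equation}\label{eig}
(\log|\lambda_\pm|)'=-\lambda_\pm/b+o(|A|).
\end{equation}
Since $A\to0$, this forces $\int^\infty|A|\,ds=\infty$.

Suppose that $\lambda_-<0$. If $\lambda_+>0$, then $(\log(|\lambda_-|/\lambda_+))'\ge|A|/(2b)$, so $|A|=|\lambda_-|$ for large $s$. The same holds trivially if $\lambda_+<0$. By \eqref{eig}, $|\lambda_-|$ is then increasing, which is absurd.

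So $A$ is positive definite, $|A|=\lambda_+$, and \eqref{eig} gives $\lambda_+\sim b/s$. The function $m=1/\lambda_-$ satisfies $m'=1/b+o(m/s)$. This gives first $m=O(s)$, and then $m\sim s/b$. We have proved that
\begin{equation}\label{Aasy}
sA(s)\to b\,\mathrm{Id},\qquad\|\xi(s)\|\le C/s .
\end{equation}

In Steps 3 to 5 we assume that, for some $\vartheta\in[0,\frac1{10}]$ and all large $s$,
\begin{equation}\label{H}
\kappa_i\sup_y|\Phi_{i+1}/\gamma_{i+1}|^{p_i-1}\le\kappa_i+\vartheta+\frac{C}{\log s},\qquad i=1,2,
\end{equation}
and we prove that
\begin{equation}\label{goal}
\sup_y|\Phi_i(y,s)-\Phi_i^*(y/\sqrt s)|\le C\eps(s),\qquad\eps(s)=s^{3\vartheta-1}\log s .
\end{equation}
By Proposition \ref{p:ode}$(iii)$, \eqref{H} holds with $\vartheta=\frac1{10}$. Then \eqref{goal} implies \eqref{H} with $\vartheta=0$, and a second application gives \eqref{main}. Note that under \eqref{H}, the factor $e^{\delta\sigma}$ in Lemma \ref{l:bar} is at most $Cs^\vartheta$ on intervals $[s-\sigma,s]$ with $\sigma\le\log(1+s)$. The use of such intervals goes back to \cite{HV2}.

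\smallskip
\noindent\textbf{Step 3: A weighted estimate.} For $|y|\le\sqrt s$, apply Lemma \ref{l:bar} to $\xi$ on $[s-\sigma,s]$, with $k=4$ and $e^{\sigma}=\jp y^2$. By \eqref{Aasy},
$$|\xi(y,s)|\le Cs^{\vartheta-1}\jp y^2 .$$
This also holds for $|y|\ge\sqrt s$, since $\xi$ is bounded. Hence $\|Q(\xi)\|\le Cs^{2\vartheta-2}$.

We now use Duhamel's formula for \eqref{xi} and Lemma \ref{l:spec}. We integrate forward for $P_3\xi$, and from $s=+\infty$ for $P_0\xi$ and $P_1\xi$. This gives $\|\xi-H_A\|\le Cs^{2\vartheta-2}$. By \eqref{Aode} and Lemma \ref{l:quad}, $A'=-A^2/b+O(s^{2\vartheta-3})$. With \eqref{Aasy}, this means that $(A^{-1})'=\mathrm{Id}/b+O(s^{2\vartheta-1})$. Therefore
$$A=\frac bs\,\mathrm{Id}+O(s^{2\vartheta-2}\log s).$$

As in \cite{GNZ}, introduce the corrected profile and the remainder
$$\varphi_i(y,s)=\Phi_i^*\Big(\frac y{\sqrt s}\Big)+\frac{\alpha_i\gamma_ibNd_i}{s},\qquad\Lambda_i=\frac{\Phi_i-\varphi_i}{\alpha_i\gamma_i}.$$
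We have $(\gamma_i-\varphi_i)/(\alpha_i\gamma_i)=H_{(b/s)\mathrm{Id},\,i}+O(|y|^4/s^2)$ on all of $\RN$. So
\begin{equation}\label{weighted}
\|\Lambda(s)\|\le Cs^{2\vartheta-2}\log s .
\end{equation}
At $y=0$, this shows that $\Phi_i(0,s)-\gamma_i$ is exactly of order $1/s$.

\smallskip
\noindent\textbf{Step 4: The inner region.} The function $\Lambda$ solves \eqref{eta} with an additional source $R_i/(\alpha_i\gamma_i)$. Here $c_i$ is averaged between $\Phi$ and $\varphi$, and
$$R_i=-\partial_s\varphi_i+\mu_i\Delta\varphi_i-\tfrac12y\cdot\nabla\varphi_i-\alpha_i\varphi_i+\varphi_{i+1}^{p_i}.$$
The profile satisfies $\frac12z\cdot\nabla\Phi_i^*+\alpha_i\Phi_i^*=(\Phi_{i+1}^*)^{p_i}$, so $|R_i|\le C/s$ on $\RN$. For $|y|\le\sqrt s$, Taylor expansion gives $R_i=s^{-1}\mathcal R_i(y/\sqrt s)+O(s^{-2})$, where $\mathcal R_i$ is smooth and even. By \eqref{d},
$$\mathcal R_i(0)=\alpha_i\gamma_ibN(\kappa_id_{i+1}-\alpha_id_i-2\mu_i)=0 .$$
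Hence $|R_i|\le C\min(s^{-1},s^{-2}\jp y^2)$ on $\RN$.

Use Duhamel's formula on $[s-\log s,s]$. Apply Lemma \ref{l:bar} with $k=4$ to the initial term, which is controlled by \eqref{weighted}, and with $k=2$ to the source. For any fixed $K$ and $|y|\le K\sqrt s$, we get
\begin{equation}\label{inner}
|\Lambda(y,s)|\le C_Ks^{1+\vartheta}s^{2\vartheta-2}\log s+Cs^{\vartheta-2}\int_0^{\log s}(e^\sigma+|y|^2)\,d\sigma\le C_K\eps(s).
\end{equation}

\smallskip
\noindent\textbf{Step 5: The outer region.} Fix a small $r_0$, and then $K$ such that $(1+bK^2)^{-1}\le r_0/2$. Let $\Dc=\{|y|>K\sqrt s\}$. By \eqref{inner}, there is $t_1<T$ such that $r\le r_0$ on $\partial\Dc$ for $t\ge t_1$. We take $t_1$ so close to $T$ that Proposition \ref{p:ode}$(ii)$ applies at all later times.

Consider a point $(x,t)$ of $\Dc$ with $t\ge t_1$. If $(x,t')\in\partial\Dc$ for some $t'\in[t_1,t]$, then $r(x,t)\le3r_0$. Otherwise $(x,t_1)\in\Dc$, so $x$ lies outside a fixed neighborhood of $a$, where $w$ is bounded and $r\to0$ uniformly. Thus $r\le3r_0$ in $\Dc$ for large $s$.

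If $r_0$ is small enough, it follows that $c_i\le\alpha_i/2$ in $\Dc$ for large $s$. There,
$$\eps'+(\alpha_i-c_i)\eps\ge\alpha_i\eps/4\ge c/s .$$
So a large multiple of $\eps(s)\one$ is a supersolution of the equations for $\pm\Lambda$ in $\Dc$. By \eqref{inner}, it dominates $\pm\Lambda$ on the parabolic boundary. Lemma \ref{A:comp} gives $|\Lambda|\le C\eps(s)$ in $\Dc$. This proves \eqref{goal}, and hence \eqref{main}.

\smallskip
\noindent\textbf{Step 6: The final profile.} We follow the scheme of \cite{Z98}. Away from $a$ the solution is bounded, so it converges in $C^2_{loc}$ to a limit $w^*$. Fix $K$ with $bK^2\ge8$. Let $x_n\to a$ with $x_n\neq a$, and define $\tau_n\to0$ by $|x_n-a|^2=K^2\tau_n|\log\tau_n|$.

By \eqref{lims}, $w^{x_n,T,\tau_n}\to\Wb^{\,bK^2}$ for $t<0$, and $r(x_n,T-\tau_n)\le\frac18$ for large $n$. By Proposition \ref{p:ode}$(ii)$, the rescaled solutions are uniformly bounded on $B_{1/2}\times[-1,0)$. So they are equicontinuous near $(0,0)$ up to $t=0$, and
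$$\tau_n^{\alpha_i}w_i^*(x_n)\to\gamma_i(bK^2)^{-\alpha_i}.$$
Since $K^2\tau_n\sim|x_n-a|^2/(2|\log|x_n-a||)$, this is part $(iii)$ of Theorem \ref{th1}.
\end{proof}

\section{Stability of the blowup profile.}\label{s:stab}

\begin{proof}[Proof of Proposition \ref{p:pers}]
Let $g\in\Os_c$, and let $\mathcal N$ be a bounded open neighborhood of the blowup set. Since $w$ is bounded outside $\mathcal N$, there is a time $t_0$ at which $E(t_0)$ is as small as we wish and $r(x,t_0)\le\frac1{16}$ for $x\notin\mathcal N$. For nearby data, $E(t_0)$ is still small and $r(x,t_0)\le\frac18$ for $x\notin\mathcal N$. By Proposition \ref{p:ode}, these data belong to $\Os_c$ and have no blowup point outside $\mathcal N$. This proves that $\Os_c$ is open, and proves $(i)$.

Let $a$ be nondegenerate. At the fixed time $s_1$, condition \eqref{allomega} is open with respect to the data, the blowup time and the blowup point. By \eqref{trap}, it implies nondegeneracy. So, for data near $g$, all blowup points near $a$ are nondegenerate.

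If the uniqueness statement fails, there are data $g_n\to g$ with blowup points $a_n\ne a_n'$, both tending to $a$. Let $\xi^n$ and $\tilde\xi^n$ be the corresponding solutions of \eqref{xi}. Along a subsequence, $(a_n'-a_n)/|a_n'-a_n|$ tends to a unit vector $\omega$. Then
$$\frac{\xi^n(s_1)-\tilde\xi^n(s_1)}{|a_n'-a_n|}\to\widehat{\partial_\omega w}(s_1)\in\Cc_1(2).$$
So $\xi^n(s_1)-\tilde\xi^n(s_1)\in\Cc_1(2)$ for large $n$. By \eqref{trap}, $\xi^n-\tilde\xi^n$ grows exponentially. This is impossible, because it is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $g\in\Gs$. By Proposition \ref{p:prof}, properties $(i)$--$(iii)$ hold, $g\in\Os_c$, and the unique blowup point is nondegenerate. By Proposition \ref{p:pers}, all nearby data lie in $\Os_c$ and have exactly one blowup point, which is nondegenerate and close to $a$. They belong to $\Gs$, again by Proposition \ref{p:prof}. The continuity of $T$ is part of Proposition \ref{p:ode}$(i)$.
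\end{proof}

\appendix

\section{Some elementary lemmas.}

\begin{lemma}[Comparison principle]\label{A:comp}
Let $\Dc$ be relatively open in $\RN\times(t_1,t_2]$, and let $c_1,c_2\ge0$ be bounded. Let $G\in C(\overline\Dc;\R^2)$ be bounded from below, with $G\ge0$ on $\overline\Dc\setminus\Dc$. Assume that, near each point of $\Dc$ where $G_i<0$, the function $G_i$ is of class $C^{2,1}$ and
$$\partial_tG_i-\mu_i\Delta G_i\ge c_iG_{i+1}.$$
Then $G\ge0$.
\end{lemma}

\begin{proof}
Let $\widetilde G=G+\eps e^{Kt}(1+|x|^2)\one$, where $\eps>0$ and $K>2N\max\mu_i+\max\sup c_i$. If $\widetilde G$ is not positive, some $\widetilde G_i$ has a first zero, at a point of $\Dc$. There $G_i<0$ and $\partial_t\widetilde G_i-\mu_i\Delta\widetilde G_i\le0$. But the assumption gives $\partial_t\widetilde G_i-\mu_i\Delta\widetilde G_i>c_i\widetilde G_{i+1}\ge0$. Hence $\widetilde G>0$, and we let $\eps\to0$.
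\end{proof}

\begin{lemma}[A universal bound]\label{A:ode}
Let $Y\in C^1((-d,d);\R^2)$ satisfy $Y_i'\ge c|Y_{i+1}|^{p_i}$. Then $[Y(0)]\le C/(cd)$, where $C=C(p,q)$.
\end{lemma}

\begin{proof}
By scaling, take $c=d=1$. If $Y_i(\frac12)\ge4^{\alpha_i}\gamma_i$ for both $i$, comparison with $\Wb^{3/4}$ gives a contradiction. So the two components cannot both be large and positive at $\frac12$. By the symmetry $Y(\lambda)\mapsto-Y(-\lambda)$, they cannot both be large and negative at $-\frac12$.

By the same symmetry, it suffices to exclude that $Y_i(0)=M$ is large and positive. In that case, put $M'=M^{p_{i+1}}/8$. On $[0,1)$ we have $Y_i\ge M$ and $Y_{i+1}'\ge8M'$. By the first observation, $Y_{i+1}(\frac12)<M'$. Hence $Y_{i+1}\le-M'$ on $(-1,\frac14]$. It follows that $Y_i(-\frac12)\le M-\frac12(M')^{p_i}\le-M$, since $pq>1$. This contradicts the second observation.
\end{proof}

\begin{lemma}[Density of the range of the linearized flow]\label{A:control}
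Let $0<t_0<T$. Every continuous, compactly supported $\psi:\RN\to\R^2$ is a uniform limit of functions $\zeta_\phi(t_0)$ with $\phi\in(C_c^\infty)^2$.
\end{lemma}

\begin{proof}
We use the following backward uniqueness theorem \cite{LM}. Let $\mathsf A\ge0$ be self-adjoint on a Hilbert space, and let $\mathsf B(t)$ be uniformly bounded operators. Then a solution of $\eta'+\mathsf A\eta=\mathsf B(t)\eta$ on $[0,\tau]$ with $\eta(\tau)=0$ vanishes identically.

Let $\mathsf S(t,t')$ be the evolution operator of \eqref{lin}, and let $0<t_1<t_0$. On $L^2\times L^2$, the adjoint of $\mathsf S(t_1,0)$ is the solution operator of an equation of the above form, with $\mathsf A=-\operatorname{diag}(\mu_i)\Delta$. So it is injective, and $\mathsf S(t_1,0)(C_c^\infty)^2$ is dense in $L^2\times L^2$. Since $\mathsf S(t_0,t_1)$ is bounded from $L^2$ to $L^\infty$, we can approximate $\mathsf S(t_0,t_1)\psi$ uniformly by functions $\zeta_\phi(t_0)$. Finally, $\mathsf S(t_0,t_1)\psi\to\psi$ uniformly as $t_1\to t_0$.
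\end{proof}

\begin{lemma}[A Sard-type lemma]\label{A:sard}
Let $S\subset\R^n\times\R^d$. Assume that for each $P\in S$ there is a subspace $\mathcal K_P$, of dimension at most $n$, which contains:

\noindent - a nonzero vector of $\{0\}\times\R^d$;

\noindent - every limit of $(P_k-P)/|P_k-P|$ with $P_k\in S\setminus\{P\}$ and $P_k\to P$.

\noindent Then the projection of $S$ to $\R^n$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
Enlarge $\mathcal K_P$ so that its dimension is $n$. Its projection to $\R^n$ still lies in a hyperplane. For each $\eps>0$ there is $r(P,\eps)>0$ such that
$$\operatorname{dist}(P'-P,\mathcal K_P)\le\eps|P'-P|\qquad\text{for }P'\in S,\ |P'-P|<r(P,\eps).$$
Take $\eps=\frac14$ and a countable dense family of $n$-planes. We can then split $S$ into countably many bounded sets $S'$, each with a plane $\mathcal K$ such that $\operatorname{dist}(P'-P,\mathcal K)\le\frac12|P'-P|$ for all $P,P'\in S'$. The orthogonal projection to $\mathcal K$ is bi-Lipschitz on $S'$. So, for $r\le1$, any subset of $S'$ is covered by at most $C(S')r^{-n}$ balls of radius $r$ centered in that subset.

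Fix $\eps\in(0,1)$ and let $S_k'=\{P\in S':r(P,\eps)>1/k\}$. For $P\in S_k'$ and $r<1/k$, the projection of $S\cap B(P,r)$ to $\R^n$ has diameter at most $2r$ and lies within $\eps r$ of an affine hyperplane. Its outer measure is therefore at most $C\eps r^n$. Hence the projection of $S_k'$ has outer measure at most $C'(S')\eps$. The sets $S_k'$ increase to $S'$, so the same bound holds for $S'$. We conclude by letting $\eps\to0$.
\end{proof}

\end{document}
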